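\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\EE}{\mathbb{E}}

\title{The Brun--Titchmarsh Theorem without computation\footnote{AMS
classification: 11N13, 11N36, 11L07. Keywords: Brun--Titchmarsh Theorem,
Selberg sieve, M\"obius function.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $C$, a sufficiently long interval of length $N$ holds no
more than $2N/(\log N+C)$ primes. The case $C=3.53$ is a theorem of Ramar\'e
and Schlage-Puchta. Our proof needs no numerical work: we run Selberg's sieve
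a little beyond the square root and show that its remainder term cancels.
\end{abstract}

\section{Introduction}

We shall prove the following bound.

\begin{thm}\label{main}
Let $C\ge0$. If $N$ is large enough in terms of $C$, then for every $M\ge0$
\[
  \pi(M+N)-\pi(M)\le\frac{2N}{\log N+C}.
\]
\end{thm}

Montgomery \& Vaughan \cite{MV73} obtained $C=5/6$, Selberg
\cite[section 22]{Sel} reached $C=2.81$, and Ramar\'e \& Schlage-Puchta
\cite{RS} gave $C=3.53$, the largest value we know of. Yamada \cite{Yam} has
$C=0.8601$ for all $N>1$. As for the factor~2, Granville \cite{Gran} shows
that lowering it for sifted intervals would rule out Siegel zeros.

In \cite{Sel} and \cite{RS} the remainders of the sieve are bounded in
absolute value, so that every constant matters. Thus \cite{RS} requires a
tabulated discrepancy function modulo 210, a family of Euler products, and a
polynomial majorant of degree 25 found and checked by
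computer.\footnote{The functional in section 7 of \cite{RS} appears to omit
the factors $(S^2/N)^{r+1}$ of section~6. We have not redone that computation,
and nothing here depends on it.} None of this is needed if one keeps the signs
of the sieve weights and uses the next estimate.

\begin{thm}\label{mob}
As $x\to\infty$, uniformly in the real number $\xi$ and the integer $b\ge1$,
\[
  \sum_{n\le x,\ (n,b)=1}\mu(n)\,e(\xi/n)=o(x).
\]
\end{thm}

This lets us sieve up to $K\sqrt N$ for any fixed $K$, and the gain of order
$\log K$ outweighs all the constants. To prove Theorem~\ref{mob}, we write
$n=kpd$ with $k$ small and $p$ a small prime. Parseval's identity gives
cancellation unless the integers $\lfloor\xi/d\rfloor$ often agree
modulo~$p$. When they do so for many $p$, the number $\xi$ is near a fraction
whose numerator contains all the large prime factors of $d$, and the prime
number theorem for progressions applies.

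Several ideas are borrowed. Extracting small primes with the Tur\'an--Kubilius
inequality is K\'atai's form \cite{Kat} of a method of Daboussi.
Lemma~\ref{few} is the counting argument familiar from list decoding (see
\cite{GRS} for the Chinese remainder setting). Closest in spirit is OpenAI's
work on Jacobsthal's function \cite{OAI}. There, as we recall it, residues
modulo very small primes are frozen, and a large discrepancy then forces many
residue classes to come from one rational number. We use that idea, but no
result of \cite{OAI} or of \cite{RS}.

Throughout, $p$ and $\ell$ are primes, $e(t)=e^{2\pi it}$, and $\bar n$ is the
inverse of $n$ to the modulus at hand. For a set $\cR$ of primes we put
$H(\cR)=\sum_{p\in\cR}1/p$.

\section{Four classical estimates}

Besides the prime number theorem and Mertens' formulae, we quote the following
facts. Their implied constants are absolute.

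\medskip\noindent
\emph{The sieve bound} \cite[Theorem 2.2]{HR}. For any set $\cR$ of primes and
any $t\ge1$,
\begin{equation}\label{sieve}
  \#\{n\le t:\ n\text{ has no prime factor in }\cR\}
  \ll t\prod_{p\in\cR,\ p\le t}(1-1/p).
\end{equation}

\noindent
\emph{The Tur\'an--Kubilius inequality} \cite[chapter III.3]{Ten}. For any set
$\cR$ of primes not exceeding $t$,
\begin{equation}\label{TK}
  \sum_{n\le t}\Bigl(\sum_{p\in\cR,\ p\mid n}1-H(\cR)\Bigr)^2\ll tH(\cR).
\end{equation}

\noindent
\emph{The prime number theorem for progressions}, in its M\"obius form
\cite[section 11.3 and its exercises]{MV07}. There is a $c>0$ such that, for
each $q$, all characters $\chi$ modulo $q$ with at most one exception satisfy
\begin{equation}\label{PNT}
  \sum_{n\le t}\mu(n)\chi(n)\ll t\exp(-c\sqrt{\log t})
\end{equation}
whenever $q\le\exp(c\sqrt{\log t})$. The exceptional character also satisfies
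\eqref{PNT} when $q\le\sqrt{\log t}$.

\medskip\noindent
\emph{The main term of Selberg's sieve} with the weights of Barban \& Vehov
(Graham \cite{Grah}; see also \cite[Theorem 1.1]{CCHM}). For $z\ge2$, put
$\lambda_d=\mu(d)\log(z/d)$ when $d\le z$ and $\lambda_d=0$ otherwise. Then
\begin{equation}\label{graham}
  \sum_{d_1,d_2}\frac{\lambda_{d_1}\lambda_{d_2}}{[d_1,d_2]}=\log z+O(1).
\end{equation}

\section{The integers $\lfloor\xi/d\rfloor$ modulo small primes}
\label{coll}

Sections \ref{coll} to \ref{minor} prove Theorem~\ref{mob}. We put
$f(n)=\mu(n)$ if $(n,b)=1$ and $f(n)=0$ otherwise, and set
\[
  m_d=\lfloor\xi/d\rfloor,\qquad y=\log x,\qquad Y=\exp(y^{1/40}),\qquad
  \eta=(\log y)^{-4}.
\]
We fix an integer $A\ge10$ and let $x$ tend to infinity. In these three
sections estimates may depend on $A$, but never on $\xi$ or $b$.

Let $\cP$ be the set of primes in $(y^2,y^A]$, so that
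$H(\cP)=\log(A/2)+o(1)$. For an integer $m$, let
\[
  w(m)=\sum_{p\in\cP,\ p\mid m}\frac1p .
\]
Always $w(m)\le H(\cP)\ll1$. Counting the prime factors of $m$ gives
\begin{equation}\label{w}
  w(m)\ll1/y\qquad\text{when }0<|m|\le2x^4.
\end{equation}

\begin{defi}
A reduced fraction $\tau=T/D$ is \emph{popular} if
\[
  1\le D\le x,\qquad|\xi-\tau|\le x^2,\qquad w(T)\ge\eta .
\]
It is \emph{major} if in addition $D\le Y$ and $|\xi-\tau|\le xY$. For a major
$\tau$, let $\cS_\tau$ be the set of $n\le x$ whose prime factors larger than
$Y$ all divide $T$. Let $\cE$ be the union of the sets $\cS_\tau$.
\end{defi}

\begin{lem}\label{few}
Distinct popular fractions $T/D$ and $T'/D'$ have $1\le(T,T')\le2x^4$. There
are $O(1/\eta)$ popular fractions.
\end{lem}

\begin{proof}
The gcd divides $TD'-T'D$, which is non-zero and at most $2x^4$ in absolute
value. Given $r$ popular fractions, inclusion-exclusion and \eqref{w}
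therefore yield $H(\cP)\ge r\eta-O(r^2/y)$. For large $x$ this is false when
$r=\lceil(H(\cP)+1)/\eta\rceil$.
\end{proof}

Outside $\cE$, the integers $m_d$ seldom agree modulo the primes of $\cP$.

\begin{lem}\label{rare}
Let $d\le x$ with $d\notin\cE$. Then $w(m_d-m_{d'})\le2\eta$ for all but
$O(x/(\eta Y))$ of the integers $d'\le x$.
\end{lem}

\begin{proof}
Let $d'\ne d$ satisfy $w(m_d-m_{d'})>2\eta$, and write in lowest terms
\[
  \tau=\frac TD=\frac{m_d-m_{d'}}{1/d-1/d'} .
\]
Then
\begin{equation}\label{slope}
  T(d'-d)=Ddd'(m_d-m_{d'}),\qquad
  |\xi-\tau|=\frac{|\{\xi/d\}-\{\xi/d'\}|}{|1/d-1/d'|}\le\frac{x^2}{|d'-d|}.
\end{equation}
The first relation shows that $D\mid d'-d$ and that
$w(T)\ge2\eta-w(d'-d)\ge\eta$. So $\tau$ is popular. By Lemma~\ref{few}, it is
enough to check that each popular $\tau$ comes from $O(x/Y)$ values of $d'$.

If $D>Y$, this follows from $D\mid d'-d$. If $|\xi-\tau|>xY$, then
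$|d'-d|<x/Y$. Otherwise $\tau$ is major. As $d\notin\cS_\tau$, we can fix a
prime $\ell>Y$ dividing $d$ but not $T$, and \eqref{slope} forces
$\ell\mid d'-d$.
\end{proof}

\section{Summing over $\cE$}

On $\cS_\tau$, the phase $\xi/n$ will take the shape covered by the next
lemma.

\begin{lem}\label{hybrid}
Let $X$ be large and $U=\exp((\log X)^{1/3})$. If $q\le U$, $(h,q)=1$ and
$\rho$ is real with $|\rho|\le XU$, then
\[
  \sum_{n\le X,\ (n,q)=1}\mu(n)\,e\Bigl(\frac\rho n+\frac{h\bar n}q\Bigr)
  \ll\frac X{(\log X)^{1/5}} .
\]
\end{lem}

\begin{proof}
Discard the $n\le X/\log X$. On the remaining range $e(\rho/t)$ has total
variation $O(U\log X)$. Expand $e(h\bar n/q)$ in characters modulo $q$. By the
bound for Gauss sums, each coefficient has modulus at most
$\sqrt q/\phi(q)\ll q^{-2/5}$. By partial summation, the characters that obey
\eqref{PNT} on this range contribute together
\[
  \ll U^2X(\log X)\exp(-\tfrac c2\sqrt{\log X})\ll X/\log X .
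\]
At most one character is left, and only if $q>\frac12\sqrt{\log X}$. Its
contribution is trivially $O(Xq^{-2/5})$.
\end{proof}

\begin{lem}\label{major}
We have $\sum_{n\in\cE}f(n)e(\xi/n)=o(x)$.
\end{lem}

\begin{proof}
By Lemma~\ref{few}, there are $O(1/\eta)$ major fractions, and the numerators
of any two share $O(y)$ primes. So \eqref{sieve} gives
$|\cS_\tau\cap\cS_{\tau'}|\ll x(\log Y)/y$, and the overlaps contribute $o(x)$
in all. It is therefore enough to prove that, for each major $\tau=T/D$,
\begin{equation}\label{one}
  \sum_{n\in\cS_\tau}f(n)e(\xi/n)\ll x/\log Y .
\end{equation}
Let $\cQ$ be the set of primes that divide $T$ but not $b$, and put
\[
  \Pi=\prod_{p\le x,\ p\notin\cQ}(1-1/p)^{-1}.
\]
By \eqref{sieve}, the sum in \eqref{one} has $O(x(\log Y)/\Pi)$ non-zero
terms. We may thus assume that $\Pi\le(\log Y)^2$.

In a non-zero term write $n=uv$ with $v=(n,T)$. Then $u$ is coprime to $T$ and
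has no prime factor above $Y$. As
$\sum_{n\le x}\sum_{p\mid n,\,p\le Y}\log p\ll x\log Y$, only $O(x/\log Y)$
terms have $\log u>(\log Y)^2$, and we discard them.

Fix one of the remaining $u$, and put $q=Du$ and $\rho=\xi-\tau$. We have
$(T,q)=1$, so $T/v\equiv T\bar v\pmod q$ whenever $v\mid T$. Moreover
$f(v)1_{v\mid T}=(g*\mu)(v)$, where $g$ is the indicator function of the
integers with no prime factor in $\cQ$. Hence
\begin{equation}\label{conv}
  \sum_{\substack{v\le x/u\\ v\mid T}}f(v)\,e\Bigl(\frac\xi{uv}\Bigr)
  =\sum_{\substack{mr\le x/u\\ (mr,q)=1}}g(m)\mu(r)\,
   e\Bigl(\frac\rho{umr}+\frac{T\bar m\bar r}q\Bigr).
\end{equation}

When $X=x/(um)$ is at least $e^{\sqrt y}$, Lemma~\ref{hybrid} applies to the
sum over $r$, because $|\rho|/(um)\le XY$ and $q,Y\le\exp(y^{1/6})$. Since
$\sum_{m\le x}g(m)/m\le\Pi$, these $m$ contribute $O(x\Pi y^{-1/10}/u)$.

In the other terms $r<e^{\sqrt y}$. For each such $r$ we have
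$x/(ur)\ge\sqrt x$, so \eqref{sieve} gives
$\sum_{m\le x/(ur)}g(m)\ll x\Pi/(ury)$. These terms contribute
$O(x\Pi y^{-1/2}/u)$.

Finally $\sum_u1/u\ll\log Y$. Summing our bound for \eqref{conv} over $u$, we
get $O(x(\log Y)^3y^{-1/10})=O(x/\log Y)$.
\end{proof}

\section{Summing outside $\cE$}\label{minor}

Put
\[
  S(k)=\sum_{d\le x/k,\ d\notin\cE}f(d)\,e\Bigl(\frac\xi{kd}\Bigr).
\]
We have to bound $S(1)$. We first bound an average of $S(kp)$, over
multipliers $k$ that are well spread modulo $p$ and yet have a small common
multiple.

\subsection{Choice of the multipliers}

Let $R=\lfloor y^{1/50}\rfloor$ and $j=51A$. Cut the primes of
$(y^A,y^{\log y}]$ into blocks of $R$ consecutive primes, dropping an
incomplete last block. The union $\cL$ of the blocks has $H(\cL)\to\infty$.

A \emph{box} is a sequence of $j$ blocks, repetitions being allowed. Given a
box, choose $\ell_i$ from its $i$-th block uniformly and independently, and
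put $k=\ell_1\cdots\ell_j$. Let $k_0$ be the largest value of $k$, and let $L$
be the product of all $jR$ primes of the box. By the prime number theorem, two
primes of one block have ratio $1+o(1)$. Also $\log L\le jR(\log y)^2$. Thus
\begin{equation}\label{box}
  k=(1+o(1))k_0,\qquad k\mid L,\qquad k_0\le L=Y^{o(1)}.
\end{equation}
Let $k'$ be an independent copy of $k$. Then $\Pr(k=k')\le j!/R^j\le y^{-A}$,
while a non-zero difference $k-k'$ has at most $j\log y$ prime factors in
$\cP$. Therefore
\begin{equation}\label{spread}
  \sum_{p\in\cP}\Pr(k\equiv k'\bmod p)\ll\log y .
\end{equation}

\subsection{Using Parseval's identity}

\begin{lem}\label{parseval}
Uniformly over all boxes, $\EE\sum_{p\in\cP}|S(kp)|=o(x/k_0)$.
\end{lem}

\begin{proof}
Put $X=x/k_0$. By \eqref{box}, and since $|\xi/d-m_d|<1$,
\begin{equation}\label{approx}
  S(kp)=\sum_{d\le X/p,\ d\notin\cE}f(d)\,e\Bigl(\frac{m_d}{kp}\Bigr)+o(X/p).
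\end{equation}
The error terms add up to $o(X)$. Cover $\cP$ by $O(\log y)$ intervals
$(P,2P]$ with $y^2\le P\le y^A$, and let $p$ run over the primes of $\cP$ in
one of them. It suffices to show that these $p$ contribute
$O(X(\log y)^{-3/2})$ through the main term of \eqref{approx}.

Sort the $d\le X/P$ outside $\cE$ into $L$ classes according to the residue of
$m_d$ modulo $L$. The classes with fewer than $x/\sqrt Y$ elements contribute
at most $2PLx/\sqrt Y=XY^{-1/2+o(1)}$, which is negligible. For any other
class $\cC$, put
\[
  W_p(h)=\sum_{d\in\cC,\ d\le X/p}f(d)\,e(hm_d/p).
\]
We have $e(m_d/(kp))=e(m_d\bar p/k)\,e(m_d\bar k/p)$, and the first factor is
constant on $\cC$ because $k\mid L$. So $\cC$ contributes at most
\[
  \sum_p\EE|W_p(\bar k)|
  \le\Bigl(\sum_p\Pr(k\equiv k'\bmod p)\Bigr)^{1/2}
     \Bigl(\sum_p\sum_{h\bmod p}|W_p(h)|^2\Bigr)^{1/2},
\]
by Cauchy's inequality over the pairs $(p,h)$. Parseval's identity and
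Lemma~\ref{rare} give
\[
  \sum_p\sum_{h\bmod p}|W_p(h)|^2
  \le\sum_{d,d'\in\cC}\ \sum_{p\mid m_d-m_{d'}}p
  \le4P^2\sum_{d,d'\in\cC}w(m_d-m_{d'})
  \ll\eta P^2|\cC|^2,
\]
since $x/(\eta Y)\le\eta|\cC|$. By \eqref{spread}, the contribution of $\cC$
is $O(P|\cC|\sqrt{\eta\log y})$. As $\sum|\cC|\le X/P$ and
$\eta=(\log y)^{-4}$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mob}]
Let $k\le Y$, and let $\cR$ be $\cL$ or $\cP$. Insert the weight
$H(\cR)^{-1}\sum_{p\in\cR,\,p\mid d}1$ in the sum $S(k)$. By \eqref{TK} and
Cauchy's inequality, this changes the sum by $O(xk^{-1}H(\cR)^{-1/2})$. Now
write $d=pd_1$. As $p\le Y$, we have $d\in\cE$ if and only if $d_1\in\cE$.
Further $f(d)=f(p)f(d_1)$, except for at most $x/(kp^2)$ values of $d_1$.
Hence, with an absolute constant,
\[
  |S(k)|\le\frac1{H(\cR)}\sum_{p\in\cR}|S(kp)|
  +O\Bigl(\frac x{k\sqrt{H(\cR)}}\Bigr).
\]
We apply this $j$ times with $\cL$, then once with $\cP$, and find
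\[
  |S(1)|\le\frac1{H(\cL)^jH(\cP)}
  \sum_{\ell_1,\dots,\ell_j\in\cL}\ \sum_{p\in\cP}|S(\ell_1\cdots\ell_jp)|
  +O\Bigl(\frac{jx}{\sqrt{H(\cL)}}+\frac x{\sqrt{H(\cP)}}\Bigr).
\]
Group the tuples $(\ell_1,\dots,\ell_j)$ into boxes. The sum of $R^j/k_0$ over
all boxes is at most $H(\cL)^j$, so the first term is $o(x)$ by
Lemma~\ref{parseval}. Recall that $H(\cL)\to\infty$. Together with
Lemma~\ref{major}, this gives
\[
  \limsup_{x\to\infty}\ \sup_{\xi,b}\ \frac1x
  \Bigl|\sum_{n\le x}f(n)e(\xi/n)\Bigr|\ll\frac1{\sqrt{\log(A/2)}}
\]
with an absolute constant. It remains to let $A$ tend to infinity.
\end{proof}

\section{Sieving beyond the square root}

Take the weights $\lambda_d$ of \eqref{graham}, put $B(t)=\{t\}-\frac12$, and
define
\[
  E_z(t)=\sum_{d_1,d_2}\lambda_{d_1}\lambda_{d_2}B\bigl(t/[d_1,d_2]\bigr).
\]
As $\sum|\lambda_d|\le z$, we have $|E_z(t)|\le z^2$. The square
$(\sum_{d\mid n}\lambda_d)^2$ equals $\log^2z$ when $n$ is a prime larger than
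$z$, and $(u,u+v]$ contains $v/m+B(u/m)-B((u+v)/m)$ multiples of $m$. Summing
the square over this interval and using \eqref{graham}, we obtain, for all
$u,v\ge0$,
\begin{equation}\label{selberg}
  \pi(u+v)-\pi(u)\le z+\frac v{\log z}
  +\frac{O(v)+E_z(u)-E_z(u+v)}{\log^2z}.
\end{equation}

\begin{lem}\label{mean}
As $z\to\infty$, we have $\int_u^{u'}E_z(t)\,dt=o(z^4)$ uniformly in $u$ and
$u'$.
\end{lem}

\begin{proof}
A primitive of $B(t/m)$ is $m\sum_{h\ge1}\cos(2\pi ht/m)/(2\pi^2h^2)$. Since
$\sum|\lambda_b|\le z$, it is enough to show that
\begin{equation}\label{row}
  \sum_d\lambda_d\,[d,b]\,e\bigl(\xi/[d,b]\bigr)=o(z^3)
\end{equation}
uniformly in $\xi$ and $b\le z$. Write the squarefree integer $d$ as $an$ with
$a\mid b$ and $(n,b)=1$. The left side of \eqref{row} becomes
\[
  b\sum_{a\mid b}\mu(a)\sum_{n\le z/a,\ (n,b)=1}
  \mu(n)\,e\Bigl(\frac{\xi/b}n\Bigr)\,n\log\frac{z/a}n .
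\]
The function $t\log(X/t)$ has total variation at most $X$ on $[0,X]$. By
Theorem~\ref{mob} and partial summation, the inner sum therefore has modulus
at most $\varepsilon(z/a)(z/a)^2$, where $\varepsilon$ is a fixed bounded
function that tends to $0$ at infinity. Since
$\sum_{a\le z}\varepsilon(z/a)/a^2\to0$, this proves \eqref{row}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $K\ge1$. For $0\le t\le N/2$, cut $(M,M+N]$ at the points $M+t$ and
$M+t+N/2$. The two outer pieces have total length $N/2$. By \eqref{selberg}
with $z=\sqrt N$ and the bound $|E_z|\le N$, they contain at most
$N/\log N+O(N/\log^2N)$ primes.

To the middle piece we apply \eqref{selberg} with $z=K\sqrt N$, and we average
over $t$. By Lemma~\ref{mean}, the mean value of $E_z(M+t)-E_z(M+t+N/2)$ is
$o(z^4/N)=o(N)$. So there is an absolute constant $C_0>0$ such that, as
$N\to\infty$ and uniformly in $M$,
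\begin{align*}
  \pi(M+N)-\pi(M)
  &\le\frac N{\log N}+\frac N{\log N+2\log K}+\frac{(C_0+o(1))N}{\log^2N}\\
  &=\frac{2N}{\log N}-\bigl(2\log K-C_0+o(1)\bigr)\frac N{\log^2N}.
\end{align*}
Choose $\log K=C+C_0$. For large $N$ the right side is then at most
\[
  \frac{2N}{\log N}-\frac{2CN}{\log^2N}\le\frac{2N}{\log N+C}.\qedhere
\]
\end{proof}

\end{document}
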